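# The Phase Transition of Gridless Line Spectral Estimation From Incomplete Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gridless sparse methods recover $K$ sinusoids with continuous frequencies from $L$ samples drawn at random among $M$. Existing guarantees carry logarithmic factors and say nothing when $K$ is proportional to $M$. We determine the phase transition of atomic norm minimization in this regime. For a class of random frequency sets separated by more than $4/M$, with random phases, the probability of exact recovery tends to one above a monotone curve and to zero below it. The curve is given by a convex feasibility problem that involves Gaussian noise and no missing data. In the sparse limit it is $L\sim K\ln(M/K)$. For frequencies on the grid, the same proof shows that random partial Fourier matrices follow the complex Donoho–Tanner curve.

**Index Terms.** Line spectral estimation, atomic norm, incomplete data, phase transition, universality.

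## I. Introduction

Line spectral estimation asks for the frequencies of a signal
$$y_m=\sum_{k=1}^K s_ke^{i2\pi mf_k},\qquad f_k\in[0,1),\quad s_k\in\mathbb C, \tag{1}$$
observed on a subset $\Omega$ of $M$ consecutive instants. Write $L=|\Omega|$. Yang and Xie [1] showed that $\ell_1$ optimization and the covariance fitting method SPICE have gridless limits, and that these limits are atomic norm methods. Without noise, atomic norm soft thresholding and homoscedastic gridless SPICE both reduce to atomic norm minimization (ANM). They asked what performance gridless methods can achieve. The most basic form of that question is how many samples ANM needs.

With complete data, a frequency separation of about $4/M$ suffices [2], [3]. With random $\Omega$ and random phases, Tang, Bhaskar, Shah and Recht [4] proved recovery from order $\max\{\ln^2M,\,K\ln K\ln M\}$ samples. Later work removes the random phases [5] or uses Hankel matrices [6], [7]. These results are sufficient conditions that hold up to constants and logarithmic factors. They do not locate the boundary between success and failure seen in the simulations of [4].

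Such boundaries are understood for Gaussian measurements [8] and for matrices with independent entries [9], [10]. For frequencies on a grid, Donoho and Tanner [11] observed that random time samples follow the Gaussian curve, and the complex case was studied in [12], [13]. The closest rigorous result we know is that of Dudeja, Sen and Lu [14], who prove universality of the asymptotic error for strongly convex regularizers. It covers neither exact recovery nor a continuous dictionary.

This paper makes three contributions.

1. We prove that ANM has a sharp phase transition when $K$, $L$ and $M$ grow proportionally, and we give a formula for it (Theorem 1).
2. We show that the critical sample size is asymptotic to $K\ln(M/K)$ for small $K/M$ (Theorem 2).
3. We prove the complex Donoho–Tanner transition for random partial Fourier matrices (Theorem 3).

The main step shows that a stable solution of a randomly sampled problem contains a component that looks Gaussian along the frequency axis. It uses Stein's method for functions of independent bits [15] and local weak limits [16]. Making a one-sided comparison sharp by convex duality is an idea of Stojnic [17]. The passage to exact recovery adapts the golfing scheme [18] and the clipping iteration of [19].

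We write $\langle q,x\rangle=\sum_mq_m\bar x_m$ and $\|\cdot\|$ for the corresponding norm. The projection of $z\in\mathbb C$ onto the disc of radius $R$ is $[z]_R$. Gaussian variables and processes are centered and circular. A Steinhaus vector has independent entries uniform on the unit circle. Positive constants $c,C$ never depend on the problem size.

Section II collects preliminaries and Section III states the results. Section IV connects random sampling with Gaussian noise. Sections V and VI prove failure and recovery. Section VII treats the grid and Section VIII concludes.

## II. Preliminaries

### A. Atomic Norm and Certificates

Let $n$ be a large integer and $J_T=\{m\in\mathbb Z:|m|\le nT/2\}$. The observation window is $J_T$ with $T>4$ fixed, so $M\sim nT$. Write $f_k=\nu_k/n$ with $\nu_k\in\mathbb R/n\mathbb Z$, and put
$$\check q(\nu)=n^{-1/2}\sum_mq_me^{-i2\pi m\nu/n},\qquad \langle q,x\rangle=\int_0^n\check q\,\overline{\check x}\,d\nu .$$
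The spectral variable $t=m/n$ of a function of $\nu$ is thus normalized time. A function has *bandwidth* $T$ if its spectrum lies in $[-T/2,T/2]$.

The atomic norm $\|\cdot\|_{\mathcal A}$ on $\mathbb C^{J_T}$ is the dual of the norm $q\mapsto\|\check q\|_\infty$. ANM is the program
$$\min_z\|z\|_{\mathcal A}\quad\text{subject to}\quad z_\Omega=y_\Omega. \tag{2}$$

Let $\Lambda=\{\nu_k\}$ and $u_k=s_k/|s_k|$. For $\|\check q\|_\infty\le1$ define
$$\operatorname{def}(q)=\sum_k\big(1-\Re\,\bar u_k\check q(\nu_k)\big)\ge0.$$
We call $q$ a *certificate* if $\|\check q\|_\infty\le1$ and $\operatorname{def}(q)=0$. Put $\Delta(\nu)=\min\{1,\operatorname{dist}(\nu,\Lambda)^2\}$.

**Lemma 1** ([2]–[4]). *Let $\Lambda$ have spacing at least $1$ in $\mathbb R/n\mathbb Z$, $n\ge256$, or in $\mathbb R$. There are functions $A_k,B_k$ of bandwidth $4$ with $A_k(\nu_j)=B_k'(\nu_j)=1_{j=k}$ and $A_k'(\nu_j)=B_k(\nu_j)=0$, such that*
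$$\sup_\nu\sum_k(|A_k|+|B_k|)\le C,\qquad \sup_k\int(|A_k|+|B_k|)\le C. \tag{3}$$
*The function $\check q_0=\sum_ku_kA_k$ satisfies $|\check q_0|\le1-c\Delta$. It and its first two derivatives are $O((1+\operatorname{dist}(\nu,\Lambda))^{-3})$.*

These are the usual combinations of translates of the squared Fejér kernel and its derivative. The kernel decays like $|\nu|^{-4}$, and the normalized symmetric interpolation matrix is within $0.37$ of the identity in row sum norm. This gives (3) and the decay. The bound $1-c\Delta$ is [3, Lemma 2.4]. The version on $\mathbb R$ follows by letting $n\to\infty$.

Write $\mathcal IP=\sum_k(P(\nu_k)A_k+P'(\nu_k)B_k)$. By (3), forming such sums is bounded from $\ell_\infty$ to $L^\infty$ and from $\ell_2$ to $L^2$.

By Lemma 1, the certificates are the subgradients of the atomic norm at $y$, and (1) is the unique optimal decomposition of $y$. Hence $y$ solves (2) if and only if some certificate is supported on $\Omega$. Call $x$ a *descent direction* if $\Re\langle q,x\rangle\le0$ for all certificates $q\in\mathbb C^{J_T}$. If no nonzero descent direction vanishes on $\Omega$, then $y$ is the unique solution.

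**Lemma 2.** *Let $4<T'<T''$ and $\eta>0$. There is $\lambda>0$ such that every $q\in\mathbb C^{J_{T'}}$ with $\|\check q\|_\infty\le1$ and $\operatorname{def}(q)\le\lambda n$ is within distance $\eta\sqrt n$ of a certificate in $\mathbb C^{J_{T''}}$.*

The proof is in Appendix A.

### B. Signal and Sampling Model

Start with a homogeneous Poisson process with independent marks on $\mathbb R/n\mathbb Z$. Delete points by any fixed translation-invariant rule of bounded range that leaves a set $\Lambda^+$ of positive intensity and spacing at least $1$. An example is Matérn's rule, which deletes every point that has a neighbor within distance $1$. Keep each point of $\Lambda^+$ independently with probability $p\in(0,1)$ to obtain $\Lambda$.

The phases $u_k$ are independent and uniform. The moduli $|s_k|>0$ are arbitrary. The frequencies are separated by at least $1/n\sim T/M$. We denote the intensity of $\Lambda$ by $\rho T$, so that $K/M\to\rho$. We write $\Pi=(\Lambda,u)$, and use the same symbol for this model on $\mathbb R$.

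Each index of $J_T$ belongs to $\Omega$ independently with probability $\delta\in(0,1)$, so $L/M\to\delta$.

### C. Standard Tools

We use Bernstein's inequality for band-limited functions and the large sieve bound
$$\sum_{m\in J_T}\Big|\sum_kc_ke^{i2\pi m\nu_k/n}\Big|^2\le Cn\|c\|^2.$$
The following facts can be found in [20], [21].

**(P1)** Let $F$ depend on at most $Cn$ independent inputs, with $|F(\omega)-F(\omega')|\le C\sqrt{d/n}$ whenever $d$ inputs differ. For each $\eta>0$, $\mathbb P(|F-\mathbb EF|>\eta)$ is exponentially small in $n$, uniformly over such $F$.

**(P2)** A centered $1$-Lipschitz function of a Steinhaus vector has fourth moment at most $C$.

**(P3)** For a bounded set $\mathcal X$, let $W_S(\mathcal X)$ and $W_G(\mathcal X)$ denote $\mathbb E\sup_{x\in\mathcal X}|\langle e,x\rangle|$ for Steinhaus and standard Gaussian $e$. In both cases the supremum is at least half its mean with probability at least $c$. Also $W_S\le CW_G$, and $W_G(B\mathcal X)\le\|B\|W_G(\mathcal X)$ for linear $B$. For independent Bernoulli variables $b_m$, symmetrization and contraction give
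$$\mathbb E\sup_{x\in\mathcal X}\Big|\sum_m(b_m-\mathbb Eb_m)|x_m|_1\Big|\le CW_S(\mathcal X),\qquad |z|_1=|\Re z|+|\Im z|. \tag{4}$$

## III. The Phase Transition

### A. The Threshold

All processes on $\mathbb R$ below are jointly stationary with $\Pi$. We write $S_X$ for the spectral measure of $X$, and $\sigma_X$ for its density when one exists. A *stationary certificate for $T$* is a process $Q$ of bandwidth $T$ with $|Q|\le1$ and $Q(\nu_k)=u_k$ for all $k$.

**Definition 1.** Let $\delta_*(T)$ be the infimum of the $\beta\in(0,1)$ for which there are a stationary certificate $Q$ for $T$ and a Gaussian process $N$ such that
$$S_{Q-N}\le\beta S_N. \tag{5}$$
Here $N$ must be independent of $\Pi$ and have a spectral density. The infimum of the empty set is $1$.

The function $\delta_*$ is nonincreasing. We write $\delta_*(T^-)$ for its left limit.

### B. Main Results

**Theorem 1.** *Fix $T>4$ and let $n\to\infty$.*

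1. *If $\delta<\delta_*(T)$, the probability that $y$ solves (2) tends to $0$.*
2. *If $\delta>\delta_*(T^-)$, the probability that $y$ is the unique solution of (2) tends to $1$. The model order, frequencies and amplitudes are then recovered exactly.*

The theorem decides every point $(T,\delta)$ off the graph of $\delta_*$, where any jumps are filled in by vertical segments. In particular, the two bounds coincide for all but countably many $T$.

**Theorem 2.** *Fix $T>4$ and the law of $\Lambda^+$, and let $p\to0$. Then both $\delta_*(T)$ and $\delta_*(T^-)$ equal $(1+o(1))\rho\ln(1/\rho)$.*

The proof is in Appendix B.

**Remark 1.** If $N$ is white and (5) is imposed only on total masses, Definition 1 becomes the stationary analogue of the formula for Gaussian measurements in [8]. Random time sampling requires the inequality at every instant, and allows the noise variance to vary across the window.

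## IV. Connections of Random Sampling and Gaussian Noise

### A. Basic Cones

Let $\Pi,\Gamma,G$ be independent, where $\Gamma$ and $G$ are Gaussian with spectral densities $1_{[-2,2]}$ and $1_{[-T/2,T/2]}$. Let $\mathcal H$ be the $L^2$ space they generate. We identify an element of $\mathcal H$ with the stationary process of its translates, so $\langle X,Y\rangle=\mathbb EX(0)\overline{Y(0)}$. Write $aG$ for $G$ filtered with gain $a(t)$.

Suppose that $X$ is jointly stationary with $(\Pi,\Gamma,N)$ on a larger space. Suppose also that $N$ is Gaussian, independent of $(\Pi,\Gamma)$, with $\sigma_N=a^2$ supported in the window and $a\ge0$. Filter $N$ by $1/a$ where $a>0$, and add independent noise on the rest of the window. This produces $G$ with $N=aG$.

We call $\mathbb E[X\mid\Pi,\Gamma,G]\in\mathcal H$ the *projection* of $X$. If $\Gamma$ is not given, we first adjoin an independent copy. Projection commutes with translations, so it does not increase $S_{X-N}$. It preserves certificates and inner products with elements of $\mathcal H$.

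For $0<\beta<1$ define
$$\mathcal K_\beta=\{X\in\mathcal H:\ S_{X-aG}\le\beta a^2dt\ \text{ for some } 0\le a\in L^2[-T/2,T/2]\}.$$
For $T'\le T$, $\delta_*(T')$ is therefore the infimum of the $\beta$ for which $\mathcal K_\beta$ contains a certificate for $T'$.

**Lemma 3.** *$\mathcal K_\beta$ is a weakly closed convex cone. If $\beta<\beta'$, $Q\in\mathcal K_\beta$ and $X\in\mathcal K_{1-\beta'}$, then*
$$\Re\langle X,Q\rangle\ge c\int\sqrt{\sigma_X\sigma_Q}\,dt .$$

*Proof.* Expand $\sigma_{X-aG}$ and optimize over $a(t)$. Membership in $\mathcal K_\beta$ then means that $X$ has a spectral density and its cross density with $G$ satisfies $\Re\sigma_{X,G}\ge\sqrt{(1-\beta)\sigma_X}$ almost everywhere. This condition defines a norm closed convex cone, which is weakly closed.

For almost every $t$, the real part of the spectral density matrix of $(G,Q,X)$ is the Gram matrix of three vectors. The last two make angles at most $\arcsin\sqrt\beta$ and $\arccos\sqrt{\beta'}$ with the first. These angles sum to less than $\pi/2$. ∎

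### B. The Gaussian Component of a Sampled Vector

Let $\gamma$ be a Steinhaus vector on $J_4$, extended by zero. Let $b_m$, $m\in J_T$, be independent Bernoulli variables of mean $\beta\in(0,1)$. The independent inputs $\omega$ are the $b_m$, the $\gamma_m$, and the $n$ unit cells of the Poisson process. The marks of that process include the thinning decisions and the phases.

Call $x=x(\omega)\in\mathbb C^{J_T}$ *regular* if it has the following properties.

- **(R1)** $|x_m|\le C$.
- **(R2)** $\|x(\omega)-x(\omega')\|^2\le Cd$ whenever $d$ inputs differ.
- **(R3)** Translating the Poisson process by $s$, multiplying all phases by $e^{i\phi}$ and multiplying $\gamma_m$ by $e^{i(\phi+2\pi ms/n)}$ multiplies $x_m$ by $e^{i(\phi+2\pi ms/n)}$.

The transformations in (R3) preserve the law of $\omega$. Thus the coordinates of $x$ are uncorrelated, and $\check x$ is stationary with spectral mass $\mathbb E|x_m|^2/n$ at $m/n$. Stationary processes of bounded bandwidth and bounded second moment are tight under locally uniform convergence.

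**Lemma 4.** *Let $x$ be regular, with $x_m=0$ whenever $b_m=0$. Every sequence of $n$ has a subsequence along which $(\Pi,\check\gamma,\check x)$ converges in law to some $(\Pi,\Gamma,X)$. This limit can be extended by a Gaussian process $N$, independent of $(\Pi,\Gamma)$ and with a spectral density, such that $S_{X-N}\le\beta S_N$. In particular, the projection of $X$ lies in $\mathcal K_\beta$.*

*Proof.* Let $\partial_lF=F|_{b_l=1}-F|_{b_l=0}$, $\xi_l=b_l-\beta$ and $v=\beta(1-\beta)$. If $\mathbb E_b$ averages over $b$ only, then
$$\mathbb E_b[\xi_lF]=v\,\mathbb E_b[\partial_lF]. \tag{6}$$

*Step 1: smoothing.* Write $x_m=b_mx_m^\circ$, where $x_m^\circ=x_m|_{b_m=1}$. Fix $\tau\in(0,1/2)$. Form $\omega'$ by replacing each $b_m$, independently with probability $\tau$, by a fresh copy $b'_m$. Let $r_m$ indicate replacement and let $\mathbb E'$ average over this operation.

Put $h_m=\mathbb E'x_m^\circ(\omega')$. It does not depend on $b_m$ and is bounded uniformly in $\tau$. Jensen's inequality on the event $\{b_m=1,r_m=0\}$ gives
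$$\mathbb E\sum_m|x_m-b_mh_m|^2\le2\,\mathbb E\|x(\omega)-x(\omega')\|^2\le C\tau n, \tag{7}$$
with $C$ independent of $\tau$. For $l\ne m$,
$$h_m=\frac{\mathbb E'[r_mx_m(\omega')]}{\tau\beta},\qquad \partial_lh_m=\frac{1-\tau}{\tau^2\beta v}\,\mathbb E'[r_mr_l(b'_l-\beta)x_m(\omega')].$$
Until Step 3, constants may depend on $\tau$. These formulas show that $h$ is regular. They also show that $(\partial_{l(m)}h_m)_m$ satisfies (R1) and (R2), uniformly over all choices of $l(m)\neq m$. Moreover,
$$\|\partial_lh\|^2\le C,\qquad \sum_{k,l}\mathbb E|\partial_k\partial_lh_m|^2\le C. \tag{8}$$
The first bound is (R2). The second holds because $\mathbb E'$ multiplies the degree $d$ part of the orthogonal expansion in $b$ by $(1-\tau)^d$, and $d^2(1-\tau)^{2d}$ is bounded.

*Step 2: normality.* Put $g_m=\xi_mh_m$. A real linear combination of finitely many values of $\check g$ has the form
$$Z=\Re\langle g,\alpha\rangle=\sum_m\xi_mH_m,\qquad H_m=\Re(h_m\bar\alpha_m),$$
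where $\alpha$ is deterministic and $|\alpha_m|\le Cn^{-1/2}$. By (R3) and (8),
$$\mathbb E|\partial_mZ|^2\le Cn^{-1}\mathbb E\|\partial_mg\|^2\le C/n.$$
For $0\le s\le1$, (6) and Taylor's formula now give
$$\frac d{ds}\mathbb E_be^{isZ}=-s\,\mathbb E_b[Ve^{isZ}]+O_{L^1}(n^{-1/2}), \tag{9}$$
where
$$V=v\sum_mH_m\partial_mZ=v\sum_mH_m^2+v\sum_{m\ne l}\xi_lH_m\partial_mH_l .$$
The first term has mean $\mathbb EZ^2$ by (R3), and it concentrates by (P1). We show that the second term tends to zero.

Expanding the real parts reduces it to two sums. The first is
$$U=\frac1n\sum_{m\ne l}\theta_{ml}\,\xi_l\,\bar h_m\,\partial_mh_l ,$$
with bounded deterministic $\theta_{ml}$. The second has $h_m$ in place of $\bar h_m$. Let $U_j$ collect the terms of $U$ with $l-m=j\ne0$. By (R3), the $U_j$ are centered and uncorrelated. Each satisfies (P1) by Step 1, so $\mathbb E\max_j|U_j|\to0$.

Since $\partial_mh_l$ does not depend on $b_l$, (6) yields
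$$\begin{aligned}\mathbb E|U|^2=\sum_j\mathbb E|U_j|^2&=\frac vn\sum_{m\ne l}\theta_{ml}\,\mathbb E\big[\partial_mh_l\;\partial_l(\bar h_m\bar U_{l-m})\big]\\&\le\frac Cn\,\mathbb E\sum_{m\ne l}|\partial_mh_l|\big(|\partial_lh_m||U_{l-m}|+|\partial_lU_{l-m}|\big)\\&\le C\,\mathbb E\max_j|U_j|+\frac C{\sqrt n}\Big(\sum_{k,j}\mathbb E|\partial_kU_j|^2\Big)^{1/2}.\end{aligned}$$
By Cauchy–Schwarz and the product rule, the last sum is at most
$$\frac Cn\sum_{k,m,l}\mathbb E\big(1_{k=l}|\partial_mh_l|^2+|\partial_kh_m|^2|\partial_mh_l|^2+|\partial_k\partial_mh_l|^2\big),$$
which is bounded by (8). Hence $U\to0$ in $L^2$. For the second sum, group the terms by $l+m=j$. The groups are centered because of the phase $\phi$ in (R3), and the same estimates apply.

Thus $V-\mathbb EZ^2\to0$ in $L^1$. Integrating (9) gives
$$\mathbb E\big|\mathbb E_be^{iZ}-e^{-\mathbb EZ^2/2}\big|\to0. \tag{10}$$

*Step 3: the limit.* Let $\tau\to0$ so slowly that (10) still holds for a countable dense family of linear combinations. Pass to a subsequence along which all the processes and their spectral measures converge.

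By (10), the limit $N$ of $\check g/(1-\beta)$ is Gaussian and independent of $(\Pi,\Gamma)$. It has a bounded spectral density because $h$ is bounded. Since $h_m$ is independent of $b_m$,
$$\mathbb E\Big|b_mh_m-\frac{g_m}{1-\beta}\Big|^2=\frac{\beta^2}{1-\beta}\,\mathbb E|h_m|^2=\beta\,\mathbb E\Big|\frac{g_m}{1-\beta}\Big|^2 .$$
Now use (7), and apply Fatou's lemma to integrals of the processes against test functions. This gives $S_{X-N}\le\beta S_N$. ∎

### C. A Regularized Program

Let $4<T'\le T$, $0\le\theta\le1$, $0<\lambda<1/2$ and $R=\lambda^{-5}$. Let $\ell$ be the Huber function with $\ell(0)=0$ and gradient $[z]_R$. Define $q^*$ as the minimizer of
$$\Phi(q)=\sum_{m\in J_{T'}\setminus\Omega}\ell(q_m-\theta\gamma_m)+\frac\lambda2\|q\|^2+\frac1\lambda\operatorname{def}(q) \tag{11}$$
over $q\in\mathbb C^{J_{T'}}$ with $\|\check q\|_\infty\le1$. Every feasible $q$ has $\|q\|^2\le n$.

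**Lemma 5.** *The vector $q^*$ satisfies (R2) and (R3). For $z=\theta\gamma_m-q_m^*$ we have $\mathbb E|z-[z]_R|^2\le C\lambda^2$, with $C$ independent of $\lambda$ and $\theta$.*

*Proof.* Property (R3) follows from uniqueness. By strong convexity, $q^*$ moves by at most $\lambda^{-1}$ times the change in the gradient of $\Phi$. Changing $d$ inputs changes that gradient by at most $C(R+\lambda^{-1})\sqrt d$, where the large sieve handles the last term of (11). This proves (R2).

For fixed $\Omega$ and $\Lambda$, the same argument shows that $q^*$ is $C\lambda^{-2}$-Lipschitz in $(u,\gamma)$. Its conditional mean is zero by (R3). So (P2) gives $\mathbb E|z|^4\le C\lambda^{-8}$. Finally, $|z-[z]_R|^2\le|z|^4/R^2$. ∎

## V. Failure Below the Threshold

*Proof of Theorem 1, part 1.* Suppose that $y$ solves (2) with probability bounded away from zero along a subsequence. Use (11) with $T'=T$ and $\theta=0$.

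Whenever a certificate is supported on $\Omega$, we have $\Phi(q^*)\le\lambda n/2$. Changing $d$ inputs changes $\Phi$ by at most $C_\lambda\sqrt{dn}$ at every feasible point. By (P1), therefore, $\mathbb E\Phi(q^*)\le\lambda n$ for large $n$ in the subsequence.

The vector $x_m=1_{m\in\Omega}[q_m^*]_R$ is regular. Lemma 5 and the inequality $|[z]_R|^2\le2\ell(z)$ give
$$\mathbb E\|q^*-x\|^2\le C\lambda n,\qquad \mathbb E\operatorname{def}(q^*)\le\lambda^2n .$$
Apply Lemma 4, take a joint limit with $\check q^*$, and project. We obtain $Q_\lambda\in\mathcal H$ of bandwidth $T$ with
$$|Q_\lambda|\le1,\qquad \operatorname{dist}(Q_\lambda,\mathcal K_\delta)^2\le C\lambda,\qquad \mathbb E\sum_{\nu_k\in(0,1)}\big(1-\Re\,\bar u_kQ_\lambda(\nu_k)\big)\le\lambda^2 .$$
These conditions are closed and convex. A weak limit point as $\lambda\to0$ is therefore a stationary certificate in $\mathcal K_\delta$. Hence $\delta\ge\delta_*(T)$. ∎

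## VI. Recovery Above the Threshold

Assume $\delta>\delta_*(T^-)$. Fix $4<T_1<T_2<T_3<T_4<T$ and $\delta_1$ such that $\delta_*(T_1)<\delta_1<\delta$.

### A. Limiting Descent Directions

A certificate in Definition 1 may touch the unit circle away from $\Lambda$, and its spectrum may have gaps. The next lemma shows that a slightly longer window removes both difficulties.

**Lemma 6.** *Let $Y\in\mathcal K_{1-\delta_1}$ satisfy $\Re\langle Y,Q\rangle\le0$ for every certificate $Q\in\mathcal H$ for $T_2$. Then $\langle Y,\Gamma\rangle=0$.*

*Proof.* Take $(Q,N)$ as in Definition 1 for $T_1$, with $\beta<\delta_1$. Let $\epsilon=(T_2-T_1)/2$, and let $O$ be the open $\epsilon$-neighborhood of $\operatorname{supp}S_N$.

*Step 1: $\sigma_Y$ vanishes on $O$.* For $|t_0|<\epsilon$, multiply $Q$, $N$ and the phases by $e^{i(\phi-2\pi t_0\nu)}$, where $\phi$ is independent and uniform. This preserves stationarity, the law of $\Pi$ and the independence of $N$. It shifts all spectra by $t_0$.

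After projection we have a certificate for $T_2$ in $\mathcal K_\beta$. Its spectral density is positive wherever $\sigma_N(\cdot-t_0)$ is. Lemma 3 gives $\sigma_Y\,\sigma_N(\cdot-t_0)=0$ almost everywhere. Integrating over $t_0$ proves the claim. So $Y$ is orthogonal to every process with spectrum in $O$.

*Step 2: certificates with a prescribed envelope.* Let $\psi\in\mathcal H$ be real, vanish on $\Lambda$, and have bounded derivatives up to order four. For small $\theta>0$ we construct $Q_\theta$ with spectrum in $O$ such that
$$Q_\theta(\nu_k)=u_k,\qquad |Q_\theta|\le1-\theta\psi. \tag{12}$$

Let $\varphi\ge0$ be an even Schwartz function of bandwidth $\epsilon$ with $\varphi(0)=1$. Put $\kappa(\nu)=|\nu|\varphi(\nu)$. At infinity, $(2\pi t)^2\hat\kappa(t)\to-2$ and $\hat\kappa'(t)=O(|t|^{-3})$. After dilating $\varphi$, we may assume that $\hat\kappa$ has no zeros in $|t|\ge\epsilon/4$.

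Use a smooth low-pass filter equal to $1$ on $[-\epsilon/4,\epsilon/4]$ to write
$$\psi=\psi_0+\kappa*\psi_1,$$
where $\psi_0$ is bounded and has bandwidth $\epsilon$. The function $\psi_1$ is also bounded. Indeed, it is obtained from $\psi''''$ by a multiplier that is $O(t^{-2})$ together with its derivative, and such a multiplier has an integrable kernel.

Write $Q[\Lambda,u]=\mathbb E[Q\mid\Pi]$ and $u_k^s=u_k\operatorname{sgn}(\nu_k-s)$. The pair $(\Lambda,u^s)$ has the law of $\Pi$. With $c_0=1/(2\int\kappa)$, set
$$Q_\theta(\nu)=\big(\tfrac12-\theta\psi_0(\nu)\big)Q[\Lambda,u](\nu)+\int\big(c_0-\theta\psi_1(s)\big)(\nu-s)\varphi(\nu-s)\,Q[\Lambda,u^s](\nu)\,ds .$$
For small $\theta$, both coefficients are positive. The triangle inequality gives $|Q_\theta|\le1-\theta\psi$. At $\nu_k$, all terms have phase $u_k$, so (12) holds.

*Step 3: perturbation.* Let $P\in\mathcal H$ be bounded with bandwidth $T_2$, and put
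$$P_1(\nu)=P(\nu)-\sum_kP(\nu_k)\,\varphi(\nu-\nu_k)\,\mathbb E[\bar u_kQ(\nu)\mid\Lambda].$$
Then $P_1$ is bounded and vanishes on $\Lambda$, and $P-P_1$ has spectrum in $O$.

For a large constant $C_1$, use a fixed smooth cutoff to choose $\psi$ such that
$$\psi(\nu_k+d)=\Re\big(\bar u_kP_1'(\nu_k)\big)d+C_1d^2\qquad(|d|\le1/4),$$
and $\psi\ge\|P_1\|_\infty$ elsewhere. Outside these intervals, (12) gives $|Q_\theta+\theta P_1|\le1$. Inside them, Bernstein's inequality gives $Q_\theta=u_k+O(d)$ and $P_1=P_1'(\nu_k)d+O(d^2)$. Therefore
$$|Q_\theta+\theta P_1|^2\le1-\theta(2C_1-C)d^2+O(\theta^2d^2),$$
with $C$ independent of $C_1$. For large $C_1$ and small $\theta$, the process $Q_\theta+\theta P_1$ is thus a certificate for $T_2$.

Step 1 now gives $\Re\langle Y,P\rangle\le0$. Multiplying $P$ by phases shows that $\langle Y,P\rangle=0$. Clipped and filtered copies of $\Gamma$ are admissible choices of $P$ and converge to $\Gamma$. ∎

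### B. Approximate Certificates

**Lemma 7.** *Let $\Omega_1$ be a Bernoulli subset of $J_T$ of density $\delta_1$. There is a decomposition in $\mathbb C^{J_{T_4}}$,*
$$\gamma=q+z+r,\qquad \|r\|/\sqrt n\to0\ \text{ in probability}, \tag{13}$$
*where $q$ is a nonnegative multiple of a certificate and $z$ is supported on $\Omega_1$.*

*Proof.* Use (11) with $T'=T_3$ and $\Omega=\Omega_1$. On $J_{T_3}$ put
$$x_m=1_{m\notin\Omega_1}[\theta\gamma_m-q_m^*]_R.$$
This vector is regular, and $\Re\langle x,\theta\gamma-q^*\rangle\ge\|x\|^2$. The first-order optimality condition therefore gives, for every feasible $q$,
$$\|x\|^2+\Re\langle x,q\rangle-\lambda^{-1}\operatorname{def}(q)\le\theta\,\Re\langle x,\gamma\rangle+\lambda n. \tag{14}$$

To take limits in (14), fix a Schwartz function $w\ge0$ of integral $1$ and bandwidth $T_3-T_2$. Define
$$F(X,\Pi)=\sup_P\Big\{\Re\int wX\bar P-\lambda^{-1}\sum_kw(\nu_k)\big(1-\Re\,\bar u_kP(\nu_k)\big)\Big\},$$
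where $P$ ranges over functions on $\mathbb R$ of bandwidth $T_2$ with $|P|\le1$.

Extend $(\check x,\Pi)$ periodically. Let $P_s$ be a maximizer for this pair viewed from $s$, chosen measurably and periodically in $s$. Then
$$\check q(\nu)=\int w(\nu-s)P_s(\nu-s)\,ds$$
is feasible in (11). For this $q$, the quantity $\Re\langle x,q\rangle-\lambda^{-1}\operatorname{def}(q)$ is the integral of $F$ over the translates $s\in[0,n]$. Its expectation is $n\,\mathbb EF(\check x,\Pi)$.

Take a subsequence from Lemma 4 along which $\mathbb E\|x\|^2/n$ tends to its limit superior, denoted $e^2$. The functions $P$ are equicontinuous, $w$ decays rapidly and second moments are bounded, so $\mathbb EF$ converges to its value at the limit. Also $\mathbb E\langle x,\gamma\rangle/n=\mathbb E\,\check x(0)\overline{\check\gamma(0)}$ converges, since $\check\gamma(0)$ has a bounded fourth moment.

Any stationary certificate for $T_2$ can be inserted for $P$ in the limit. After projection we obtain $X\in\mathcal K_{1-\delta_1}$ with $\|X\|\le e$ and
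$$e^2+\Re\langle X,Q\rangle\le\theta\,\Re\langle X,\Gamma\rangle+\lambda \tag{15}$$
for every certificate $Q\in\mathcal H$ for $T_2$.

Now let $\theta\to0$ along any sequence, with any $\lambda\le\theta^3$. Some certificate lies in $\mathcal K_\beta$ with $\beta<\delta_1$. For it, Lemma 3 and (15) give
$$(e/\theta)^2\le\Re\langle X/\theta,\Gamma\rangle+\theta. \tag{16}$$
Hence $X/\theta$ is bounded. Dividing (15) by $\theta$ shows that each weak limit point satisfies the hypotheses of Lemma 6. So $\langle X/\theta,\Gamma\rangle\to0$, and (16) gives $e/\theta\to0$.

Given $\eta>0$, choose $\theta$ so that $e\le\eta\theta$ for all $\lambda\le\theta^3$. We have $\operatorname{def}(q^*)\le\lambda\Phi(q_0)\le C\lambda n$. For small $\lambda$, Lemma 2 gives a certificate $q'\in\mathbb C^{J_{T_4}}$ with $\|q'-q^*\|\le\eta\theta\sqrt n$. Together with Lemma 5, this yields
$$\limsup_n\ n^{-1}\,\mathbb E\big\|(\gamma-q'/\theta)_{\Omega_1^c}\big\|^2\le C\eta^2 .$$
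Let $\eta\to0$ slowly with $n$. ∎

### C. From Approximate to Exact Recovery

The residual in (13) is small only in energy. An arbitrarily small proportion of fresh samples makes it negligible against the atomic norm, with no logarithmic loss.

**Lemma 8.** *Let $r\in\mathbb C^{J_{T_4}}$ satisfy $\|r\|/\sqrt n\to0$ in probability. Let $\Omega_2$ be an independent Bernoulli subset of $J_T$ of fixed density $\epsilon>0$. Then*
$$\sup\{|\langle r,x\rangle|:\ \|x\|_{\mathcal A}\le1,\ x_{\Omega_2}=0\}\to0\quad\text{in probability}.$$

*Proof.* Condition on $r$ with $\|r\|\le\eta\sqrt n$. We may assume that $\Omega_2$ contains independent Bernoulli sets with indicators $b^{(j)}$ and densities $\epsilon_j=\epsilon2^{-j}$, $j\ge1$. Put
$$T^{(j)}=T-(T-T_4)2^{1-j},\qquad \eta_1=\eta,\qquad \eta_{j+1}=\eta_j^{5/4},\qquad r^{(1)}=r.$$

Suppose that $r^{(j)}$ is supported on $J_{T^{(j)}}$ and has norm at most $\eta_j\sqrt n$. Set $v_m=(1-b_m^{(j)}/\epsilon_j)r_m^{(j)}$. Then $\langle r^{(j)},x\rangle=\langle v,x\rangle$ whenever $x_{\Omega_2}=0$. The entries of $v$ are conditionally independent and centered, so
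$$\mathbb E|\check v(\nu)|^4\le C(\eta_j/\epsilon_j)^4.$$

Split $\check v$ into $[\check v]_{\sqrt{\eta_j}}$ and a remainder. Apply to both parts the trapezoidal multiplier that equals $1$ on $J_{T^{(j)}}$ and $0$ outside $J_{T^{(j+1)}}$. It fixes $v$, contracts $L^2$ and has norm at most $C2^j$ on $L^\infty$. We get $v=p^{(j)}+r^{(j+1)}$ with
$$\|\check p^{(j)}\|_\infty\le C2^j\sqrt{\eta_j},\qquad \mathbb E\|r^{(j+1)}\|^2\le Cn\eta_j^3/\epsilon_j^4 .$$
By Markov's inequality, the induction continues except with probability $C\sqrt{\eta_j}/\epsilon_j^4$. If it never stops, the supremum is at most $C\sum_j2^j\sqrt{\eta_j}$. Both this bound and the total failure probability tend to zero with $\eta$. ∎

**Lemma 9.** *Suppose that (13) holds for a Bernoulli set $\Omega_1$, whose density may depend on $n$. Let $\Omega_2,\Omega_3$ be independent Bernoulli sets of fixed density $\epsilon>0$. With probability tending to one, no nonzero descent direction vanishes on $\Omega_1\cup\Omega_2\cup\Omega_3$.*

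*Proof.* All limits in this proof are in probability.

*Step 1: such a direction has small $\ell_1$ norm in time.* Let $\mathcal N$ be the set of descent directions that vanish on $\Omega_1\cup\Omega_2$ and have $\|x\|_{\mathcal A}\le1$. It is independent of $\gamma$ and $\Omega_3$.

By (13), $\Re\langle\gamma,x\rangle\le|\langle r,x\rangle|$ on $\mathcal N$, and Lemma 8 makes the right side uniformly small. The same holds for $-\gamma$ and $\pm i\gamma$. So $\sup_{\mathcal N}|\langle\gamma,x\rangle|\to0$, and (P3) gives $W_S(\mathcal N)\to0$, where only the coordinates in $J_4$ are used.

Apply (4) to the indicators of $\Omega_3$. There is a deterministic sequence $\zeta_n\to0$ such that, with probability tending to one, every $x\in\mathcal N$ that vanishes on $\Omega_3$ lies in
$$\mathcal X=\{x:\ \|x\|_{\mathcal A}\le1,\ x_{\Omega_2}=0,\ \|x_{J_4}\|_1\le\zeta_n\}.$$
The set $\mathcal X$ is independent of the signal.

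*Step 2: $\mathcal X$ has small width.* Let $g$ be standard Gaussian on $J_4$. Its entries of modulus at most $\zeta_n^{-1/2}$ contribute at most $\zeta_n^{1/2}$ to $|\langle g,x\rangle|$ on $\mathcal X$. The other entries form a vector of norm $o(\sqrt n)$, to which Lemma 8 applies. By (P3), $W_G(\mathcal X)\to0$.

*Step 3: $\mathcal X$ contains no descent direction of atomic norm one.* Given $\Lambda$, the vector $q_0$ is a bounded linear image of the Steinhaus vector $u$. By (P3),
$$\sup_{\mathcal X}|\langle q_0,x\rangle|\to0. \tag{17}$$

Let $A_k^+,B_k^+,\mathcal I^+$ be given by Lemma 1 for $\Lambda^+$, and identify functions with their coefficient vectors. Put
$$\mu_k(x)=|\langle A_k^+,x\rangle|_1+|\langle B_k^+,x\rangle|_1.$$
Condition on $\Lambda^+$ and apply (4) to the thinning decisions. This gives
$$\sup_{\mathcal X}\Big|\sum_{\Lambda^+\setminus\Lambda}\mu_k(x)-(1-p)\sum_{\Lambda^+}\mu_k(x)\Big|\to0. \tag{18}$$

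Let $x\in\mathcal X$ be a descent direction. Suppose that $v\in\mathbb C^{J_T}$, $\|\check v\|_\infty\le C$, and $\check v=\check v'=0$ on $\Lambda$. Then $|\check v|\le C\Delta$, so $q_0+ce^{i\phi}v$ is a certificate for every $\phi$. Hence
$$|\langle v,x\rangle|\le C|\langle q_0,x\rangle|. \tag{19}$$

First take $v$ to be a combination of the $A_k^+,B_k^+$ at points of $\Lambda^+\setminus\Lambda$, with unimodular coefficients. By (17) and (19), $\sum_{\Lambda^+\setminus\Lambda}\mu_k(x)\to0$. By (18), $\sum_{\Lambda^+}\mu_k(x)\to0$.

Next take $\check v=\check q-\mathcal I^+\check q$ with $\|\check q\|_\infty\le1$, and maximize over $q$. We obtain
$$\|x\|_{\mathcal A}\le C|\langle q_0,x\rangle|+C\sum_{\Lambda^+}\mu_k(x)\to0,$$
uniformly over descent directions in $\mathcal X$. A nonzero descent direction can be scaled to have atomic norm one, so Step 1 completes the proof. ∎

*Proof of Theorem 1, part 2.* With $\epsilon=(\delta-\delta_1)/2$, we can couple the sets so that $\Omega\supset\Omega_1\cup\Omega_2\cup\Omega_3$. Apply Lemmas 7 and 9. ∎

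**Remark 2.** The transition is never trivial. If $\delta_*(T)=1$, part 1 would give failure along some sequence $\delta_n\to1$. But (13) holds with $q=0$ when the density of $\Omega_1$ tends to one, so Lemma 9 with $\epsilon=1/2$ gives recovery. Thus $\delta_*(T)<1$. Inequality (20) below gives $\delta_*(T)>0$.

## VII. Extension: Frequencies on the Grid

**Theorem 3.** *Let each frequency $k/M$ be present independently with probability $\rho\in(0,1)$, with independent uniform phases. Observe each time sample independently with probability $\delta$. For a standard complex Gaussian $g$, put*
$$\delta_{\rm grid}(\rho)=\min_{\tau>0}\big\{\rho(1+\tau^2)+(1-\rho)\,\mathbb E(|g|-\tau)_+^2\big\}.$$
*The probability that complex $\ell_1$ minimization recovers the signal exactly tends to $1$ if $\delta>\delta_{\rm grid}(\rho)$, and to $0$ if $\delta<\delta_{\rm grid}(\rho)$.*

*Proof.* Repeat the proof of Theorem 1 with $n=M$ and $\Lambda^+=\mathbb Z/n\mathbb Z$. The variable $\nu$ and all translations are integers, time indices are taken modulo $n$, and every window is the whole circle.

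Each auxiliary construction simplifies. The $A_k$ are unit impulses and derivative conditions are omitted. Lemma 2 holds by resetting $\check q(\nu_k)$ to $u_k$. In Lemma 7, $w$ is the unit impulse. In Lemma 8, the multipliers are the identity. It remains to compute the threshold and replace Lemma 6.

Suppose that (5) holds with $\mathbb E|N(0)|^2=\tau^{-2}$. The certificate value nearest to $N(k)$ is $u_k$ on $\Lambda$ and $[N(k)]_1$ elsewhere. Comparing total masses in (5) shows that $\beta$ is at least the expression in braces.

Conversely, take $N$ white and let $Q$ take these nearest values. Then $Q-N$ is white, and (5) holds with equality for that expression. So the threshold is $\delta_{\rm grid}(\rho)$. This $Q$ has positive spectral density everywhere, so Lemma 3 gives $Y=0$ directly in Lemma 6. ∎

## VIII. Conclusion

Gridless recovery from random samples has a sharp phase transition. Its location is determined by how closely a dual certificate can follow Gaussian noise at every instant of the observation window. In the sparse limit, the continuous dictionary has the same leading sample cost $K\ln(M/K)$ as the grid.

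The results concern noiseless data and give no rate of convergence. We have not found a closed form for $\delta_*$ off the grid, nor excluded jumps in $T$. Lemma 4 is not specific to ANM, and it may also help to determine the exact asymptotic error of the denoising methods of [1].

## Appendix

### A. Proof of Lemma 2

At most $\sqrt\lambda\,n$ points have $1-\Re\,\bar u_k\check q(\nu_k)>\sqrt\lambda$. Let $B$ be their $\lambda^{-1/4}$-neighborhood, so that $|B|\le2\lambda^{1/4}n$. Take a Schwartz function $w\ge0$ of integral $1$ and bandwidth $T''-T'$. Put $\chi=w*1_B$ and
$$Q_1=(1-\chi)\check q+\chi\check q_0.$$
Then $|Q_1|\le1$ and $\int_0^n|Q_1-\check q|^2\le4|B|$.

As $\lambda\to0$, the nonnegative function $1-\Re\,\bar u_kQ_1$ tends to zero at $\nu_k$, uniformly in $k$. So does its derivative there, because its second derivative is bounded. By Lemma 1, adding a uniformly small function gives $Q_2$ with $Q_2(\nu_k)=u_k$ and $\Re\,\bar u_kQ_2'(\nu_k)=0$.

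Now $f=|Q_2|^2-1$ has double zeros on $\Lambda$, satisfies $|f'''|\le C$, and is bounded above by some $e=e(\lambda)\to0$. Taylor's formula at distance $e^{1/3}$ gives $f''(\nu_k)\le Ce^{1/3}$. Treating distances below and above $e^{1/3}$ separately, we get $f\le Ce^{1/3}\Delta$.

By convexity of $|\cdot|^2$, the function $(1-s)Q_2+s\check q_0$ is a certificate when $s$ is a large multiple of $e^{1/3}$. Its distance from $\check q$ is at most $\eta\sqrt n$ for small $\lambda$. ∎

### B. Proof of Theorem 2

*Lower bound.* Let (5) hold with $\mathbb E|N(0)|^2=\tau^{-2}$. Since $|Q|\le1$,
$$\beta\ge\mathbb E(|g|-\tau)_+^2\ge e^{-(\tau+1)^2}.$$
Let $Y=\sum_ku_k\kappa(\cdot-\nu_k)$, where $\kappa$ is Schwartz and $\hat\kappa=1$ on the window. There $\sigma_Y=\rho T$. Also $\langle Q,Y\rangle=\rho T$ and $\langle N,Y\rangle=0$.

By (5), $N$ has bandwidth $T$, and so does $Q-N$. Cauchy–Schwarz gives $\rho T\le\sqrt\beta\,\tau^{-1}\sqrt{\rho T^2}$. Hence
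$$\beta\ge\rho\big(\sqrt{\ln(1/\beta)}-1\big)_+^2, \tag{20}$$
which implies $\delta_*(T)\ge(1-o(1))\rho\ln(1/\rho)$.

*Upper bound.* Write $l=\ln(1/\rho)$. Fix a small $\eta>0$ and
$$\max\{4,(1-\eta)T\}<T_1<T_2<T_3<T_4<T.$$
Choose a Schwartz kernel with $\kappa(0)=1$ and $\int\hat\kappa^2\le(1+2\eta)/T$, where $\hat\kappa$ is positive on $(-T_1/2,T_1/2)$ and zero elsewhere. Then $|\kappa(\nu)|\le1-c\min\{1,\nu^2\}$.

Let $Y=\sum_ku_k\kappa(\cdot-\nu_k)$. Let $N=aG$ have variance $(1-3\eta)/l$, with $a$ proportional to $\hat\kappa$. Then
$$\sigma_Y=\beta_0a^2,\qquad \rho l\le\beta_0\le(1+O(\eta))\rho l.$$

*Step 1: a certificate within $o(\sqrt\rho)$ of $N+Y$.* Points with a neighbor within distance $\rho^{-1/2}$ have intensity $O(\rho^{3/2})$. Replace their terms in $Y$ by the certificate of Lemma 1 for those points. The remaining errors in values and derivatives on $\Lambda$ are uniformly $O(\rho^{3/2})$, and we remove them by Lemma 1.

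For small $\rho$ this gives a certificate $Q_1$ with $\|Q_1-Y\|^2=O(\rho^{3/2})$ and $|Q_1|\le1-c\Delta$. Moreover, $|Q_1|\le\eta/2$ beyond some fixed distance $D$ from $\Lambda$.

Let $E(\nu)$ equal a small constant $c_1$ within distance $D$ of $\Lambda$, and $1-\eta$ elsewhere. Take a Schwartz function $w\ge0$ of integral $1$ and bandwidth $T_2-T_1$, and put $c_2=c_1/\int\nu^2w$. Call $s$ *good* if
$$|N(\nu)|\le E(\nu)+c_2(\nu-s)^2\quad\text{for all }\nu.$$
Then $F=(w*1_{\rm good})N$ has bandwidth $T_2$ and $|F|\le E+c_1$. Near $\Lambda$, Taylor's formula makes $F$, $F'$ and $F''$ all $O(c_1^{1/3})$. So $Q=Q_1+F-\mathcal IF$ is a certificate when $c_1$ is small.

Apply the Borell inequality [21] to $N$ on unit intervals. Since $(1-\eta)^2>1-3\eta$, a violation where $E=1-\eta$ has probability $O(\rho^{1+c})$. The same bound holds where $E=c_1$, because a given unit interval is within distance $D$ of $\Lambda$ with probability $O(\rho)$. The quadratic term makes these bounds summable over the intervals.

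Hölder's inequality now gives $\|F-N\|^2=o(\rho)$. By (3), $\|\mathcal IF\|^2=O(\rho/l)$. Thus $\|Q-N-Y\|^2=o(\rho)$.

*Step 2: spreading the error in time.* The error $Q-N-Y$ is a centered function of a Poisson process and Gaussian noise, so it has a spectral density. Modulate as in Step 1 of Lemma 6, and average the projections over $|t_0|<(T_3-T_2)/2$. Let $\tilde a$ be the corresponding average of $a(\cdot-t_0)$. Minkowski's inequality gives a certificate $\tilde Q$ with
$$\sqrt{\sigma_{\tilde Q-\tilde aG}}\le\sqrt{\beta_0}\,\tilde a+o(\sqrt\rho)\,1_{|t|\le T_3/2}. \tag{21}$$
Here $\tilde a\ge c/\sqrt l$ on $[-2,2]$.

*Step 3: covering the edges.* Let $N_1$ be a unit variance filtering of $G$, with a smooth nonnegative gain supported in the window and positive on $[-T_4/2,T_4/2]$. Put $R=\sqrt{2l}$. By Gebelein's maximal correlation inequality, the covariance function of $[N_1]_R-N_1$ is at most $\rho^2$ times that of $N_1$ in modulus. Its spectral density is therefore $O(\rho^2)$.

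Filter $[N_1]_R/R$ by a smooth nonnegative multiplier that equals $1$ for $|t|\le T_3/2$ and $0$ for $|t|\ge T_4/2$. The result $P$ is bounded, so
$$Q_e=\check q_0+c(P-\mathcal IP)$$
is a certificate for $T_4$.

Given $\Lambda$, the coefficients $u_k$, $P(\nu_k)$ and $P'(\nu_k)$ have bounded covariance operators, by the large sieve. With (3) and stationarity, this shows that $\check q_0$ and $\mathcal IP$ have spectral densities $O(\rho)$. Hence, for a gain $a_e\ge0$ that is at least $c/\sqrt l$ on $|t|\le T_3/2$,
$$\sqrt{\sigma_{Q_e-a_eG}}\le C\rho\,a_e+C\sqrt\rho\,1_{|t|\le2}. \tag{22}$$

For fixed small $\mu>0$, (21) and (22) show that the certificate $(1-\mu)\tilde Q+\mu Q_e$ satisfies (5) with gain $(1-\mu)\tilde a+\mu a_e$ and
$$\beta=(1+C\mu+o(1))^2\beta_0.$$
Let $\rho\to0$, then $\mu\to0$, then $\eta\to0$. Since $\delta_*(T)\le\delta_*(T^-)\le\delta_*(T_4)$, the theorem follows. ∎
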